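\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\QH}{\mathcal{QH}}
\newcommand{\op}{\mathcal{O}\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Ep}{Ep}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
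\numberwithin{equation}{section}

\title{Bers slices for $G$-opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex simple Lie group. We prove Gehring's theorem for $G$-opers: a transverse oper on the disk stays transverse under all small perturbations if and only if it is Anosov. On a closed Riemann surface, quasi-Hitchin opers form a bounded domain, are transverse, and extend continuously to their limit maps. This answers two questions of Lema. We then show that two central theorems about Bers slices fail for every $G$ of rank at least two, on every surface with a short geodesic. The Bers density conjecture is false, and cusps are not dense in the boundary, which contains a smooth real hypersurface.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Gehring's theorem and the Bers slice}

A locally injective holomorphic map from the unit disk $\DD$ to $\mathbb P^1$ is determined, up to a M\"obius transformation, by its Schwarzian derivative. Let $S$ be the set of Schwarzians of injective maps, and $T\subset S$ the set of Schwarzians of conformal maps onto quasidisks. By the Kraus--Nehari theorem \cite{Neh}, $S$ is bounded for the norm $\sup(1-|z|^2)^2|q(z)|$. Ahlfors \cite{Ahl} showed that $T$ is open, and Gehring proved the converse.

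\begin{thm}[\cite{Geh}]\label{thm:gehring}
The set $T$ is the interior of $S$.
\end{thm}

Let $X=\Gamma\backslash\DD$ be a closed Riemann surface. The $\Gamma$-invariant elements of $S$ form the set $S(X)$ of projective structures on $X$ with injective developing map. Those with quasi-Fuchsian holonomy form the \emph{Bers slice} $T(X)$. It is a bounded domain, a model for Teichm\"uller space, and the interior of $S(X)$ \cite{Zhu,Shi}. Two deep results describe its boundary.

\begin{description}
\item[Density] The closure of $T(X)$ is $S(X)$. This was conjectured by Bers \cite{Ber} and proved in \cite{Bro,BB,NS,Ohs}.
\item[Cusps] Groups with parabolic elements are dense in $\partial T(X)$ \cite{McM}.
\end{description}

In this article we ask which of these statements survive in higher rank.

\subsection{Transverse opers and Anosov opers}

Let $G$ be a complex simple Lie group of adjoint type, with exponents $m_1,\dots,m_l$, simple roots $\Delta$, full flag manifold $\cB$ and symmetric space $\mathbb X$. A $G$-oper on $\DD$ is given by holomorphic differentials $q=(q_1,\dots,q_l)$ of degrees $m_j+1$, and $q=0$ is the Fuchsian oper \cite{BD}. We set
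\[
|q|(z)=\max_j\,(1-|z|^2)^{m_j+1}|q_j(z)|,\qquad \norm q=\sup_{\DD}|q|,
\]
and let $\op_\DD(G)$ be the Banach space of opers of finite norm. Its $\Gamma$-invariant elements form the space $\op_X(G)$ of opers on $X$.

An oper has a developing map $\cD:\DD\to\cB$. Lema \cite{Lem} also attached to it an \emph{Epstein--Poincar\'e surface} $\Ep:\DD\to\mathbb X$. Write $d$ for the hyperbolic distance and $\vec d$ for the vector-valued distance in $\mathbb X$.

\begin{defi}
An oper on $\DD$ is \emph{transverse} if $\cD(z)$ and $\cD(w)$ are transverse flags whenever $z\ne w$. It is \emph{Anosov} if there are $c,C>0$ such that
\[
\alpha\big(\vec d(\Ep(z),\Ep(w))\big)\ge c\,d(z,w)-C\qquad\text{for all }z,w\in\DD,\ \alpha\in\Delta .
\]
We denote by $\cS$ the set of transverse opers, and put $\cS(X)=\cS\cap\op_X(G)$.
\end{defi}

For $PGL_2(\CC)$, transverse means injective. For $PGL_n(\CC)$, it means that no nonzero solution of the associated ODE of order $n$ vanishes to order $k$ at one point and to order $n-k$ at another, for $0<k<n$. An oper on a closed surface is Anosov exactly when its holonomy is $\Delta$-Anosov \cite{KLP1,BPS}.

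Following \cite{Lem}, the set $\QH(X)$ of \emph{quasi-Hitchin} opers is the component of the Fuchsian oper in the set of Anosov opers on $X$. It is the higher rank Bers slice.

\subsection{Main results and open questions}

Lema gave sufficient conditions for an oper to be Anosov, by estimating the second fundamental form of $\Ep$. Our first result is an exact criterion for transverse opers. For $PGL_2(\CC)$ it is a form of Theorem \ref{thm:gehring}.

\begin{thm}\label{thm:A}
The set $\cS$ is a closed and bounded subset of $\op_\DD(G)$. A transverse oper lies in the interior of $\cS$ if and only if it is Anosov. In that case $\cD$ extends to a continuous transverse map $\overline\DD\to\cB$.

Moreover, there are $c,C>0$, depending only on $G$, such that if $\cS$ contains the ball of radius $r$ about $q$, then the surface of $q$ satisfies
\begin{equation}\label{eq:main}
\alpha\big(\vec d(\Ep(z),\Ep(w))\big)\ge c\,r\,d(z,w)-C\qquad\text{for all }z,w\in\DD,\ \alpha\in\Delta .
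\end{equation}
\end{thm}

On closed surfaces we obtain the following.

\begin{thm}\label{thm:B}
Let $X$ be a closed hyperbolic Riemann surface.
\begin{enumerate}
\item Every quasi-Hitchin oper is transverse. Its developing map extends continuously to $\overline\DD$ by the Anosov limit map. The image $\cD(\DD)$ is locally maximally transverse, and lies in every Kapovich--Leeb--Porti domain of discontinuity in $\cB$.
\item $\QH(X)$ is a connected component of the interior of the compact set $\cS(X)\subset\op_X(G)$. In particular it is bounded, independently of $X$.
\item An oper $q\in\cS(X)$ has $\Delta$-Anosov holonomy if and only if there is $r>0$ such that, for every finite cover $X'\to X$, the ball of radius $r$ about $q$ in $\op_{X'}(G)$ lies in $\cS$.
\end{enumerate}
\end{thm}

Part (1) answers Questions 1.10 and 1.15 of \cite{Lem}. The extension property was obtained there near the Fuchsian oper, and for some $PGL_3(\CC)$-opers.

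At the boundary, the analogy with rank one breaks down. First, the Bers density conjecture is false.

\begin{thm}\label{thm:C}
Suppose that $G$ has rank at least two. For every $n$ there is $\varepsilon_0>0$ with the following property. If a closed surface $X$ has a closed geodesic shorter than $\varepsilon_0$, then the transverse Anosov opers on $X$ form at least $n$ connected components. All of these components except $\QH(X)$ are open subsets of $\cS(X)\setminus\overline{\QH(X)}$.
\end{thm}

Second, cusps are not dense.

\begin{thm}\label{thm:D}
Suppose that $G$ has rank at least two. There is $\varepsilon_0>0$ with the following property. If a closed surface $X$ has a closed geodesic shorter than $\varepsilon_0$, then there are an open set $U\subset\op_X(G)$ and a holomorphic submersion $u:U\to\CC$ such that
\[
U\cap\QH(X)=\{\re u>0\},\qquad U\cap\partial\QH(X)=\{\re u=0\}\neq\emptyset .
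\]
The holonomy of every oper on this hypersurface is a quasi-isometric embedding whose image consists of semisimple elements.\end{thm}

Quasiconformal methods are not available here. For Theorem \ref{thm:A}, we show that transversality makes $\alpha(\vec d(\Ep(z),\Ep(w)))$ pluriharmonic in $q$, up to a bounded error. Since this function is nonnegative, it controls its own derivative. We then build a perturbation along $[z,w]$ for which the derivative is proportional to $d(z,w)$. The use of perturbations spread along an orbit to force domination is due to Ma\~n\'e \cite{Man}. The principle that absence of zeros forces a gap is familiar in statistical mechanics \cite{DS}.

For Theorems \ref{thm:C} and \ref{thm:D}, we reduce transversality to the position of the zeros of finitely many exponential sums.

Other generalizations of Bers' theory appear in \cite{ES} for rank two groups, and in \cite{FPV} for hyperconvex representations. Coefficient bounds for disconjugate equations go back to Lavie \cite{Lav}. Boundaries of Anosov loci in real groups are studied in \cite{LLS,BF}. A quasi-isometric embedding which is a limit of Borel Anosov representations, without being one, is given in \cite{YZ}.

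Theorem \ref{thm:C} concerns deformations through opers on $X$, and makes no claim about components in the character variety. We also leave the following open.

\begin{ques}
Is every interior point of $\cS(X)$ in $\op_X(G)$ Anosov? Do Theorems \ref{thm:C} and \ref{thm:D} hold on every closed surface? Is $\QH(X)$ contractible?
\end{ques}

\subsection{Structure of the article}
Section \ref{sec:prelim} recalls the normal form of an oper. Section \ref{sec:compact} contains the a priori estimates, and Section \ref{sec:interior} proves Theorems \ref{thm:A} and \ref{thm:B}. Section \ref{sec:constant} studies opers with constant coefficients. Section \ref{sec:short} transplants them to closed surfaces and proves Theorems \ref{thm:C} and \ref{thm:D}. One Lie theoretic computation is deferred to the appendix.

\subsection{Notation and conventions}

\begin{description}
\item[Lie theory] We fix a Cartan subalgebra $\fh$ and a Borel subgroup $B$, with simple roots $\alpha_i$ and fundamental weights $\omega_i$. The Weyl group is $W$, its longest element is $w_0$, the real span of the coroots is $\mathfrak a$, and the Killing form is $\kappa$.

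\item[Principal triplet] We take $(e,h,f)$ with $h=\sum_{\alpha>0}\alpha^\vee$, $[h,e]=2e$ and $[e,f]=h$. We write $f=\sum f_i$ with $f_i\in\mathfrak g_{-\alpha_i}$. The triplet defines $\iota:PGL_2(\CC)\to G$. We fix a basis $e_1=e,\dots,e_l$ of $\ker\ad e$ with $[h,e_j]=2m_je_j$.

\item[Symmetric space] The point $o\in\mathbb X$ is the one fixed by $\iota(PSU(2))$, and $\mu(g)=\vec d(o,go)\in\mathfrak a$ is the Cartan projection.

\item[Representations] $V_i$ is the representation of highest weight $\omega_i$, with a Hermitian norm invariant under the stabilizer of $o$. Let $v_i$ be a unit highest weight vector, and $v_i^*$ a unit covector vanishing on all weight spaces but the lowest. The group $G$ acts on $V_i$ up to roots of unity, which affects neither norms nor vanishing.
\end{description}

The two largest singular values of $g$ on $V_i$ are $\norm g_i=e^{\omega_i(\mu(g))}$ and $e^{-\alpha_i(\mu(g))}\norm g_i$. Two flags $gB$, $g'B$ are transverse if and only if $v_i^*(g^{-1}g'v_i)\ne0$ for all $i$. We drop the index $i$ when it is fixed.

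\section{Preliminaries on opers}\label{sec:prelim}

\subsection{Normal form and frames}

On a simply connected domain in $\CC$, the developing maps of opers are the maps $\cD=\Psi B$, where
\[
\Psi^{-1}\Psi'=f+\sum_j q_je_j
\]
(see \cite{BD} or \cite[Section 3.3]{Lem}). We call $\Psi$ a \emph{solution} with coefficients $q$. If $\psi$ is a change of coordinate, then $\Psi_\psi=(\Psi\circ\psi)\,\iota(T_\psi)$ is a solution developing to $\cD\circ\psi$, where
\begin{equation}\label{eq:T}
T_\psi=\begin{pmatrix}(\psi')^{-1/2}&0\\0&(\psi')^{1/2}\end{pmatrix}
\begin{pmatrix}1&-\psi''/2\psi'\\0&1\end{pmatrix}.
\end{equation}
Its coefficients are $(\psi')^{m_j+1}q_j\circ\psi$, except that half the Schwarzian of $\psi$ is subtracted for $j=1$. We denote them by $\psi^*q$.

For an oper on $\DD$ and $g,g'\in\operatorname{Aut}(\DD)$, put
\[
\Fr(g)=\Psi_g(0),\qquad M(g,g')=\Fr(g)^{-1}\Fr(g').
\]
Then $\cD(g0)=\Fr(g)B$. The osculating map of \cite{Lem} is $\Psi\Psi_0^{-1}$, where $\Psi_0(z)=\exp(zf)$ is the Fuchsian solution, and so $\Ep(g0)=\Fr(g)o$. Hence
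\[
\vec d(\Ep(g0),\Ep(g'0))=\mu(M(g,g')).
\]

We often use the coordinate $s=\log\frac{1+z}{1-z}$ on the strip $|\im s|<\pi/2$. The coefficients $p_j$ of the oper in this coordinate satisfy
\[
q_1=(p_1-\tfrac14)\,s'(z)^2,\qquad q_j=p_j\,s'(z)^{m_j+1}\quad(j>1).
\]
Note that $(1-|z|^2)|s'(z)|=2\cos(\im s)=2/\cosh R$, where $R$ is the distance from $z$ to the real axis.

Let $a_t\in\operatorname{Aut}(\DD)$ be the translation $s\mapsto s+t$, so that $g\mapsto ga_t$ is the geodesic flow. The matrix $M(g,ga_t)$ solves a linear ODE in $t$, whose coefficients are affine functions of $((ga_t)^*q)(0)$.

\subsection{Testing transversality}

Put $F_i(z,w)=v_i^*(\Psi(z)^{-1}\Psi(w)v_i)$ and $n_i=\omega_i(h)$. It takes $n_i$ applications of $f$ to reach the lowest weight from $v_i$, and the $e_j$ raise weights. Therefore
\begin{equation}\label{eq:diag}
F_i(z,w)=b_i(w-z)^{n_i}(1+O(w-z)),\qquad b_i=v_i^*(f^{n_i}v_i)/n_i!\neq0 .
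\end{equation}
This has two consequences. If $\norm q\le C$, then $\cD(z)$ and $\cD(w)$ are transverse whenever $0<d(z,w)\le d_0(C)$. Also, Hurwitz's theorem applied to $F_i/(w-z)^{n_i}$ shows that a locally uniform limit of transverse opers is transverse.

The next lemma extends \cite[Theorem 1.13]{Lem} to arbitrary flags.

\begin{lemma}\label{lem:generic}
Given an oper on a connected domain and a flag $x$, the flag $\cD(z)$ is transverse to $x$ for all $z$ outside a discrete set.
\end{lemma}
\begin{proof}
Otherwise $\cD$ never meets the open Bruhat cell of $x$. On some open set it then takes values in a single cell, namely one of maximal dimension among those it meets. At a point $y=\cD(z)$ of this cell, the velocity of $\cD$ lies in $(\mathfrak b_x+\mathfrak b_y)/\mathfrak b_y$.

Choose a Cartan subalgebra in $\mathfrak b_x\cap\mathfrak b_y$. The velocity has a nonzero component in each negative simple root space of $\mathfrak b_y$. So $\mathfrak b_x$ contains all these root spaces, and is opposite to $\mathfrak b_y$. This is a contradiction.
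\end{proof}

\section{A priori estimates for transverse opers}\label{sec:compact}

In this section we prove analogues of the Koebe and Kraus--Nehari inequalities. Both come from the following estimate.

\begin{lemma}\label{lem:koebe}
Given $r,C>0$, there is $c>0$ with the following property. Let $\Psi,\Phi$ be solutions on $\{|z|<r\}$ with coefficients bounded by $C$, such that $\Psi(z)B$ is transverse to $\Phi(w)B$ for all $z,w$. Then $M=\Psi(0)^{-1}\Phi(0)$ satisfies $|v_i^*(Mv_i)|\ge c\norm M_i$ for all $i$.
\end{lemma}
\begin{proof}
Suppose the estimate fails along a sequence, for some $i$. Translate both solutions on the left so that $\Psi_n(0)=\Phi_n(0)=1$. The functions
\[
v^*\big(\Psi_n(z)^{-1}M_n\Phi_n(w)v\big)/\norm{M_n}
\]
have no zeros, and tend to $0$ at the origin. Pass to a subsequence along which $\Psi_n\to\Psi$, $\Phi_n\to\Phi$ and $M_n/\norm{M_n}\to M\in\operatorname{End}(V)$. By Hurwitz's theorem, $v^*(\Psi(z)^{-1}M\Phi(w)v)$ vanishes identically.

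The Cartan decomposition gives $M=kak'$, where $k,k'$ come from $G$, and $a$ is diagonal with $av=v$. By Lemma \ref{lem:generic}, there is $w$ for which the $v$-coordinate of $k'\Phi(w)v$ is nonzero. So $x=M\Phi(w)v\ne0$. The line $\CC x$ lies in the closed orbit of $\CC v$. By Lemma \ref{lem:generic} again, $v^*(\Psi(z)^{-1}x)\ne0$ for some $z$, a contradiction.
\end{proof}

We use the following facts about the slice $\mathfrak s=f+\ker\ad e$ \cite{Kos1,Kos2}. The invariant polynomials identify $\mathfrak s$ with $\fh/W$. For $A\in\mathfrak s$ we have $\mathfrak g=[\mathfrak g,A]\oplus\ker\ad e$. Every element of $f+\mathfrak b$ is conjugate into $\mathfrak s$ by the unipotent radical of $B$.

\begin{prop}\label{prop:kraus}
There is a constant $C_G$ such that $\norm q\le C_G$ for every transverse oper on $\DD$.
\end{prop}
\begin{proof}
Put $\varrho(z)=\max_j|q_j(z)|^{1/(m_j+1)}$. By M\"obius invariance it is enough to bound $\varrho(0)$. Suppose that $\varrho_n(0)\to\infty$ along a sequence of transverse opers.

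We rescale as in Zalcman's lemma \cite{Zal}. Let $z_n$ maximize $(\frac12-|z|)\varrho_n(z)$ on $|z|\le\frac12$, and let $R_n\to\infty$ be the maximum. In the coordinate $w=\varrho_n(z_n)(z-z_n)$, the new function $\varrho$ equals $1$ at the origin, and is at most $2$ on $|w|\le R_n/2$. A subsequence converges to a transverse oper on $\CC$. Its coefficients are bounded, hence constant. So it has a solution $\exp(wA)$ with $A\in\mathfrak s$ and $A\ne f$.

The function $v_1^*(\exp(tA)v_1)$ has exponential type and vanishes only at $0$. Hence it equals $b_1t^{n_1}e^{ct}$ for some $c\in\CC$. Lemma \ref{lem:koebe} gives
\[
\norm{\exp(tA)}_1\le C|t|^{n_1}|e^{ct}|\qquad\text{for all complex $t$ with }|t|\ge1 .
\]
Thus every eigenvalue of $A$ on $V_1$ equals $c$. The trace vanishes, so $A$ is nilpotent. The only nilpotent element of $\mathfrak s$ is $f$, a contradiction.
\end{proof}

Applying Lemma \ref{lem:koebe} to $\Psi_g$ and $\Psi_{g'}$, we get:

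\begin{coro}\label{cor:koebe}
For each $d_0>0$ there is $c>0$ such that every transverse oper satisfies
\[
|v_i^*(M(g,g')v_i)|\ge c\,\norm{M(g,g')}_i\qquad\text{whenever }d(g0,g'0)\ge d_0 .
\]
\end{coro}

\section{The interior of the set of transverse opers}\label{sec:interior}

We already know that $\cS$ is closed and bounded. This section proves the rest of Theorem \ref{thm:A}, and deduces Theorem \ref{thm:B}.

\subsection{Transverse Anosov opers are interior points}

We need an elementary form of the avalanche principle of Goldstein and Schlag \cite{GS}.

\begin{lemma}\label{lem:avalanche}
Let $x_1,\dots,x_{m+1}$ be unit vectors and $y_0,\dots,y_m$ unit covectors, with $|y_k(x_{k+1})|\ge c>0$ for $0\le k\le m$. If $\norm{M_k-x_k\otimes y_k}\le c^2/8$ for $1\le k\le m$, then
\[
|y_0(M_1\cdots M_mx_{m+1})|\ge(c/2)^{m+1}.
\]
\end{lemma}
\begin{proof}
If $\norm\xi\le c/2$, then $\nu=y_k(x_{k+1}+\xi)$ has modulus at least $c/2$. For $k\geq1$ we then have $M_k(x_{k+1}+\xi)=\nu(x_k+\xi')$ with $\norm{\xi'}\le c/2$. Now argue by downward induction on $k$.
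\end{proof}

\begin{prop}\label{prop:open}
A transverse Anosov oper $q$ lies in the interior of $\cS$. Its developing map extends to a continuous transverse map on $\overline\DD$.
\end{prop}
\begin{proof}
The closure of $\{g^*q\}$ for locally uniform convergence is compact. Over it, $M(g,ga_t)$ defines a continuous linear cocycle on $V=V_i$, whose first two singular values have a uniform exponential gap. By a theorem of Bochi and Gourmelon \cite{BG}, such a cocycle has a dominated splitting.

This provides unit vectors $x(g)$, unit covectors $y(g)$ and $c>0$ such that $|y(g)(x(g))|\ge c$ and, up to a scalar factor,
\begin{equation}\label{eq:dom}
M(g,ga_t)=x(g)\otimes y(ga_t)+o(1)\qquad\text{as }t\to\infty,\text{ uniformly in }g .
\end{equation}
By Corollary \ref{cor:koebe}, after decreasing $c$, we also have $|v^*(x(g))|\ge c$ and $|y(g)(v)|\ge c$.

Choose $L$ so that the error in \eqref{eq:dom} is less than $c^2/16$ for $t\ge L$ and all $i$. Let $q'$ be close to $q$ in norm. For $t\in[L,2L]$, its matrices satisfy \eqref{eq:dom} with error less than $c^2/8$. Cut a segment of length at least $L$ into pieces with lengths in $[L,2L]$. Lemma \ref{lem:avalanche}, with $y_0=v^*$ and $x_{m+1}=v$, shows that the flags of $q'$ at its endpoints are transverse.

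For lengths in $[d_0,L]$ the same follows from Corollary \ref{cor:koebe} for $q$, by perturbation. For lengths less than $d_0=d_0(C_G+1)$ it follows from \eqref{eq:diag}. So $q'\in\cS$.

Next, \eqref{eq:dom} shows that the line through $M(g,ga_t)v$ converges to $\CC x(g)$, uniformly in $g$. Letting $g$ range over rotations, we find that $\cD$ extends continuously to $\overline\DD$.

In the frame $\Fr(g)$, the flag $\cD(g(1))$ is represented by the vector $x(g)$. The flag $\cD(g(-1))$ is represented by $y(g)$, the projective limit of the covectors $v^*\circ M(ga_{-t},g)$. Since $v^*(x(g))$ and $y(g)(x(g))$ are nonzero for every $i$, the flag $\cD(g(1))$ is transverse to $\cD(g0)$ and to $\cD(g(-1))$.
\end{proof}

\subsection{Interior points are Anosov}

The following lemma supplies the perturbations. It says that the infinitesimal variation of the cocycle can be detected by Gaussians.

\begin{lemma}\label{lem:moments}
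Given $C$, there are $L,c>0$ with the following property. Let $A(s)=f+\sum p_j(s)e_j$, where the $p_j$ are holomorphic and bounded by $C$ on $|\im s|<1$. Let $J'=-[A,J]$, and let $I\supset[-L,L]$ be a real interval. Then there are an index $j$ and an integer $0\le k\le L$ such that
\[
\Big|\int_I s^ke^{-s^2}\kappa(e_j,J(s))\,ds\Big|\ge c\,|J(0)| .
\]
\end{lemma}
\begin{proof}
Suppose that this fails for $L=n$ and $c=1/n$, and normalize $|J_n(0)|=1$. We have $|J_n(s)|\le e^{C'|s|}$ for real $s$. A subsequence converges to a nonzero solution $J$ of an equation of the same form, and all moments of $e^{-s^2}\kappa(e_j,J(s))$ on $\mathbb R$ vanish. The Fourier transform of this function is entire, so $\kappa(e_j,J)\equiv0$ for all $j$.

Hence $J$ takes values in $(\ker\ad e)^\perp=\ad e(\mathfrak g)$. Let $J_k$ be its nonzero component of lowest $h$-weight $k$. The component of the equation of weight $k-2$ reads $[f,J_k]=0$. This is impossible, since $\ker\ad f\cap\ad e(\mathfrak g)=0$.
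\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
It remains to prove \eqref{eq:main}. All constants below depend only on $G$. Note that $r$ is bounded, by Proposition \ref{prop:kraus}. We may assume that $z$ and $w$ are the points $0$ and $d\ge1$ of the strip. Fix $\alpha\in\Delta$, and write $\alpha=\sum_k\alpha(\alpha_k^\vee)\,\omega_k$.

On the ball of radius $r$ about $q$, the functions $F_k=v_k^*(\Psi(0)^{-1}\Psi(d)v_k)$ are holomorphic and have no zeros. So we can define
\[
H=\sum_k\alpha(\alpha_k^\vee)\log F_k .
\]
The matrices $\Psi(0)^{-1}\Psi(d)$ and $M(1,a_d)$ are conjugate by a fixed element of $\exp\mathfrak a$. Corollary \ref{cor:koebe} therefore gives, throughout the ball,
\begin{equation}\label{eq:H}
\re H=\alpha\big(\mu(M(1,a_d))\big)+O(1).
\end{equation}
In particular $\re H+C$ is positive for some $C$. The gradient estimate for positive harmonic functions bounds the derivative $\dot H$ at $q$ in any direction $\dot q$:
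\begin{equation}\label{eq:harnack}
|\dot H|\le\frac{2\norm{\dot q}}r\,\big(\re H(q)+C\big).
\end{equation}

We now compute $\dot H$. Write $\dot A=\sum\dot p_je_j$ for the variation of the coefficients on the strip. Then
\[
\dot F_k=\int_0^d v_k^*\big(\Psi(0)^{-1}\Psi(s)\dot A(s)\Psi(s)^{-1}\Psi(d)v_k\big)\,ds .
\]
By transversality we can choose $\Psi$ with $\Psi(d)\in B$ and $\Psi(0)\in w_0B$. The integrand is then $F_k$ times the value of $\omega_k$ on the $\fh$-component of $\Ad(\Psi(s))\dot A(s)$. Let $h_\alpha\in\fh$ be the Killing dual of $\alpha$, and put $J(s)=\Ad(\Psi(s))^{-1}h_\alpha$. We obtain
\[
\dot H=\int_0^d\kappa(\dot A(s),J(s))\,ds .
\]
Here $J'=-[A,J]$, where $A=\Psi^{-1}\Psi'$. Since $\kappa(J,J)=\kappa(h_\alpha,h_\alpha)>0$, the norm $|J(s)|$ is bounded below.

Apply Lemma \ref{lem:moments} with $I=[0,d]$, centered at each integer $n\in[L,d-L]$. It gives indices $j_n$ and $k_n\le L$. For suitable $\zeta_n$ of modulus one, the perturbation
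\begin{equation}\label{eq:gauss}
\dot A(s)=\sum_n\zeta_n\,(s-n)^{k_n}e^{-(s-n)^2}e_{j_n}
\end{equation}
satisfies $|\dot H|\ge c\,(d-2L-1)$. It is bounded on the whole strip independently of $d$, so $\norm{\dot q}\le C$. Together with \eqref{eq:H} and \eqref{eq:harnack}, this proves \eqref{eq:main}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

(1) Among Anosov opers on $X$, transversality is an open condition by Theorem \ref{thm:A}. It is also a closed condition, and it holds for the Fuchsian oper. So $\QH(X)\subset\cS$, and Proposition \ref{prop:open} gives a continuous transverse extension of $\cD$.

Let $\rho$ be the holonomy, and let $\gamma\in\Gamma$ be nontrivial. By Lemma \ref{lem:generic}, $\cD(\gamma^nz)=\rho(\gamma)^n\cD(z)$ tends to the attracting flag of $\rho(\gamma)$ for generic $z$. So the extension agrees with the limit map at attracting fixed points, and hence on all of $\partial\DD$.

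Every $\cD(z)$ is thus transverse to the whole limit set. It therefore avoids the thickenings that are removed in \cite{KLP2} to form domains of discontinuity.

Local maximality means that flags close enough to $\cD(\DD)$ fail to be transverse to some point of it. This holds because the isolated zero $w=z$ of $v_1^*(\Psi(z)^{-1}\Psi(w)v_1)$ persists when $\Psi(z)$ is perturbed.

(2) Let $\Omega$ be the component of the interior of $\cS(X)$ that contains $\QH(X)$. For any two points of $\DD$ at distance at least $1$, the function $\re H+C$ is positive and pluriharmonic on $\Omega$, and satisfies \eqref{eq:H}. Harnack's inequality compares its values at two given opers of $\Omega$, with a constant independent of the points of $\DD$. So every oper in $\Omega$ is Anosov, and $\Omega=\QH(X)$.

(3) One implication follows from Theorem \ref{thm:A}. For the other, note that the perturbation \eqref{eq:gauss} is a finite sum, so $|\dot q|=O(e^{-2d(\cdot,z)})$. By residual finiteness, $X$ has finite covers whose injectivity radii tend to infinity. The Poincar\'e series of $\dot q$ for these covers converge locally uniformly to $\dot q$, and their norms converge to $\norm{\dot q}$. Using them in \eqref{eq:harnack} gives \eqref{eq:main}. \qed

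\section{Opers with constant coefficients}\label{sec:constant}

In this section we study the opers $\exp(sA)$, $A\in\mathfrak s$, on the strip. They are the models for opers near a short geodesic, and the difference between rank one and higher rank is already visible in them.

\subsection{Exponential sums}

For $\lambda\in\fh$, let $A_\lambda\in\mathfrak s$ be the element conjugate to $f+\lambda$. Put
\[
K_i^\lambda(t)=v_i^*(\exp(tA_\lambda)v_i)=v_i^*(\exp(t(f+\lambda))v_i).
\]
The flags at $s$ and $s+t$ are transverse exactly when no $K_i^\lambda(t)$ vanishes. In particular the union of the zero sets is symmetric under $t\mapsto-t$.

Define the \emph{width} of $\lambda$ by
\[
\wid(\lambda)=\inf\{|\im t|:\ t\ne0,\ K_i^\lambda(t)=0\text{ for some }i\}.
\]
Conjugation by $\exp(\CC h)$ gives $K_i^\lambda(Rt)=R^{n_i}K_i^{R\lambda}(t)$. Hence $\wid(R\lambda)=\wid(\lambda)/R$ for $R>0$.

The Fuchsian oper corresponds to $\lambda_F=h/2$ and $A_F=f+e/4$. In this case $K_i$ is a multiple of $\sinh(t/2)^{n_i}$, and the width is $2\pi$.

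The next formula is related to Kostant's solution of the Toda lattice \cite{Kos3}. We prove it in the appendix.

\begin{lemma}\label{lem:product}
For regular $\lambda$ we have $K_i^\lambda(t)=\sum_\chi c_\chi(\lambda)e^{t\chi(\lambda)}$, where $\chi$ ranges over the weights of $V_i$. The $c_\chi$ are rational functions, with $c_{w\chi}(w\lambda)=c_\chi(\lambda)$ for $w\in W$. Up to a nonzero constant,
\[
c_{\omega_i}(\lambda)=\prod_{\alpha>0}\alpha(\lambda)^{-\omega_i(\alpha^\vee)} .
\]
\end{lemma}

\begin{lemma}\label{lem:positive}
If $\lambda\in\mathfrak a$, then no $K_i^\lambda$ vanishes on $(0,\infty)$.
\end{lemma}
\begin{proof}
Let $N_{\ge0}$ be the semigroup generated by the $\exp(tf_i)$, $t\ge0$. By Lusztig \cite{Lus}, it is closed and normalized by $\exp\mathfrak a$, and $N_{>0}=N_{\ge0}\cap Bw_0B$ is a subsemigroup. The Lie product formula gives $\exp(t(f+\lambda))\in N_{\ge0}\exp\mathfrak a$ for $t\geq0$. By \eqref{eq:diag}, this element lies in $N_{>0}\exp\mathfrak a$ for small $t>0$. Taking powers, the same holds for all $t>0$.
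\end{proof}

Let $\fh^+$ be the set of $\lambda$ with $\re\alpha_i(\lambda)>0$ for all $i$. For $\lambda\in\fh^+$,
\[
K_i^\lambda(t)e^{-t\omega_i(\lambda)}\to c_{\omega_i}(\lambda)\ne0\qquad\text{as }\re t\to+\infty,
\]
uniformly for bounded $\im t$ and locally uniformly in $\lambda$. So the set
\[
\cU=\{\lambda\in\fh^+:\ \text{no }K_i^\lambda\text{ vanishes on }(0,\infty)\}
\]
is open, and $\wid$ is locally bounded below on it by a positive constant.

For $\lambda\in\cU$, let $V(\lambda)$ be the total change of the argument of $K_1^\lambda(t)e^{-t\omega_1(\lambda)}$ as $t$ runs from $0$ to $\infty$. Put
\[
m(\lambda)=V(\lambda)+\sum_{\alpha>0}\omega_1(\alpha^\vee)\arg\alpha(\lambda),\qquad\text{with }|\arg\alpha(\lambda)|<\pi/2 .
\]
This function is continuous. By \eqref{eq:diag} and Lemma \ref{lem:product}, it takes values in one coset of $2\pi\mathbb Z$. Hence \emph{$m$ is locally constant on $\cU$}. It is also invariant under positive scaling.

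\subsection{A string of zeros}

\begin{prop}\label{prop:string}
Suppose that $G$ has rank at least two.
\begin{enumerate}
\item The function $m$ is unbounded on $\cU$.
\item There is a regular element $\lambda^0$, with $\re\alpha_1(\lambda^0)=0$ and $\re\alpha_k(\lambda^0)>0$ for $k\ne1$, which is joined to $\lambda_F$ by a path in $\cU\cup\{\lambda^0\}$. Near $\lambda^0$, the width is bounded below by a positive constant where $\re\alpha_1\ge0$. It tends to $0$ as $\lambda\to\lambda^0$ with $\re\alpha_1(\lambda)<0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $x\in\mathfrak a$ satisfy $\alpha_1(x)=0$ and $\alpha_k(x)=1$ for $k\ne1$. For $\lambda$ near $x$, write $u=\alpha_1(\lambda)=\delta+i\theta$.

\smallskip\noindent\emph{Asymptotics.}
The eigenvalues of $f+\lambda$ on $V_i$ are the numbers $\chi(\lambda)$. We have $\omega_i(x)-\chi(x)\ge1$, unless $\chi=\omega_i$, or $i=1$ and $\chi=\omega_1-\alpha_1=s_1\omega_1$, where $s_1$ is the reflection in $\alpha_1$. By Lemma \ref{lem:product},
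\[
c_{s_1\omega_1}/c_{\omega_1}=-e^{u\beta},\qquad
\beta(\lambda)=\frac1u\sum_{\alpha>0,\,\alpha\ne\alpha_1}\omega_1(\alpha^\vee)\log\frac{\alpha(\lambda)}{\alpha(s_1\lambda)} .
\]
The function $\beta$ is holomorphic near $x$ and homogeneous of degree $-1$. Pairing $\alpha$ with $s_1\alpha$ gives
\[
\beta(x)=\frac12\sum_{\alpha>0,\,\alpha\ne\alpha_1}\frac{\alpha_1(\alpha^\vee)\,\alpha(\alpha_1^\vee)}{\alpha(x)}>0 .
\]
This is where the rank is used: in rank one the sum is empty.

Separate the leading eigenvalues from the others by a contour integral. Uniformly for $\lambda$ near $x$, $\re t\ge0$ and $|\im t|\le1$, we get
\begin{align}
K_i^\lambda(t)e^{-t\omega_i(\lambda)}&=c_{\omega_i}+O(e^{-\re t/2})\qquad(i\ne1),\label{eq:Ki}\\
K_1^\lambda(t)e^{-t\omega_1(\lambda)}&=(uc_{\omega_1})\,\frac{1-e^{-Z}}u+O(e^{-\re t/2}),\qquad Z=u(t-\beta).\label{eq:K1}
\end{align}
The functions $uc_{\omega_1}$ and $c_{\omega_i}$, $i\ne1$, are holomorphic and nonzero near $x$. The leading term of \eqref{eq:K1} vanishes at the points $t_k=\beta+2\pi ik/u$, and
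\begin{equation}\label{eq:tk}
\re t_k=\re\beta+2\pi k\theta/|u|^2,\qquad \im t_k=\im\beta+2\pi k\delta/|u|^2 .
\end{equation}

\smallskip\noindent\emph{The range $0<t\le1/|u|$.}
For $T\le t\le1/|u|$ we have $|Z|\le2$, and so $|1-e^{-Z}|\ge|Z|/4$. If $T$ is a large constant, the leading term of \eqref{eq:K1} dominates in this range. The leading term of \eqref{eq:Ki} dominates for all $t\ge T$. On $[0,T]$, the functions $K_i^\lambda(t)/t^{n_i}$ have no zeros for $\lambda=x$, by Lemma \ref{lem:positive}, and hence for $\lambda$ near $x$. So for $\lambda$ near $x$, the only possible positive zeros are zeros of $K_1$ with $t>1/|u|$.

\smallskip\noindent\emph{The range $t\ge1/|u|$.}
Define $\lambda(\phi,u)$ by $\alpha_1=u$ and $\alpha_k=e^{i\phi}$ for $k\ne1$. We take $\delta,\theta\ge0$, we fix a small $\phi\ne0$, and we take $u\neq0$ small in terms of $\phi$. Then $\im\beta$ has the sign of $-\phi$, and $|\im\beta|\ge c_\phi$ for some $c_\phi\in(0,1)$. For real $t$,
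\[
\re Z=\delta(t-\re\beta)+\theta\im\beta .
\]
The error in \eqref{eq:K1} is $O(e^{-1/(2|u|)})$. So the leading term is more than twice the error wherever $|\re Z|\ge c_\phi|u|/4$.

\smallskip\noindent\emph{Proof of (2).}
Take $\phi<0$. Then $\re Z\ge c_\phi|u|$ throughout the range. If $\theta=0$, the same holds with $\phi$ replaced by any $\phi'\in[\phi,0]$.

Fix a small $r>0$, and let $\lambda^0=\lambda(\phi,ir)$. Join $\lambda_F$ to $\lambda(0,r)$ inside the real Weyl chamber. Then move to $\lambda(\phi,r)$, and finally rotate $u$ from $r$ to $ir$. By Lemma \ref{lem:positive} and the estimates above, no $K_i$ has a positive zero along this path, including at its endpoint.

Let $\lambda$ be near $\lambda^0$, with $\delta\ge0$. For $|\im t|\le c_\phi/4$ and $\re t$ large, $\re Z$ is bounded below by a positive constant. So no $K_i$ vanishes there. For bounded $\re t$, the functions $K_i(t)/t^{n_i}$ have no zeros near the real axis, by continuity in $\lambda$. Hence the width is bounded below.

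Now let $\lambda\to\lambda^0$ with $\delta<0$. By \eqref{eq:tk} we can choose $k$ so that $\im t_k\to0$ and $\re t_k\to+\infty$. By Rouch\'e's theorem, $K_1$ has a zero at distance $o(1)$ from $t_k$. So the width tends to $0$.

\smallskip\noindent\emph{Proof of (1).}
Take $\phi>0$ and fix a small $\theta>0$. Let $\delta\to0^+$ through values for which $0$ lies halfway between two consecutive numbers $\im t_k$. The function $\re Z$ vanishes at
\[
t_*=\re\beta+\theta|\im\beta|/\delta .
\]
For $1/|u|\le t\le t_*/2$ we have $\re Z\le-c_\phi|u|/4$, so the leading term dominates. For $t\ge t_*/2$, the leading term is at least a constant times $\delta$, by the choice of $\delta$. The error is $O(e^{-t_*/4})$, which is much smaller. So $\lambda\in\cU$.

The change of argument on $(0,1/|u|]$ stays bounded as $\delta\to0$, since the limit has no zeros there. On $[1/|u|,\infty)$ it is that of $1-e^{-Z}$, up to a bounded error. For $t\le t_*$, write $1-e^{-Z}=-e^{-Z}(1-e^{Z})$, where the last factor has nonnegative real part. For $t\ge t_*$, the function $1-e^{-Z}$ itself has nonnegative real part. Hence $m(\lambda)=-\theta t_*+O(1)\to-\infty$.
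\end{proof}

\section{Surfaces with a short geodesic}\label{sec:short}

Throughout this section, $X$ is a closed surface with a simple closed geodesic $\gamma$ of length $\varepsilon$. We arrange that $\gamma$ acts on the strip as $a_\varepsilon$. Let $\tilde\gamma\subset\DD$ be the union of the lifts of the geodesic. The \emph{$R$-collar} of a lift is its closed $R$-neighborhood.

By the collar lemma \cite{Bus}, the distance between distinct lifts tends to infinity as $\varepsilon\to0$. All estimates below are uniform in $X$.

\subsection{The Floquet exponent}

We first show that every bounded oper on $X$ is close to one of our models near $\gamma$.

\begin{lemma}\label{lem:floquet}
Fix $C$, and let $\varepsilon$ be small. Each $q\in\op_X(G)$ with $\norm q<C$ has a solution on the strip of the form
\[
\Psi(s)=\exp(sA(q))P(s),
\]
where $P$ is $\varepsilon$-periodic, and $A(q)\in\mathfrak s$ is bounded and holomorphic in $q$. As $\varepsilon\to0$, we have $P\to1$ and $\Psi^{-1}\Psi'-A(q)\to0$, uniformly in $q$ and on closed substrips.
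\end{lemma}
\begin{proof}
The matrix $\Psi^{-1}\Psi'$ is $\varepsilon$-periodic, and uniformly bounded on closed substrips. Its Fourier expansion shows that it differs from its mean $\bar A\in\mathfrak s$ by $o(1)$ on each of them.

Normalize $\Psi(0)=1$. Then $\Psi(\varepsilon)=\exp(\varepsilon A_1)$ with $A_1=\bar A+O(\varepsilon)$. The function $\exp(-sA_1)\Psi(s)$ is periodic. It is $1+o(1)$ on a period rectangle of any closed substrip, and hence on the whole substrip.

The slice is transverse to the adjoint orbits, so $A_1=\Ad(k)A(q)$ with $k=1+o(1)$ and $A(q)\in\mathfrak s$. The element $A(q)$ is determined by the invariant polynomials of $A_1$, so it is holomorphic in $q$. Finally, replace $\Psi$ by $k^{-1}\Psi$.
\end{proof}

In particular $\rho(\gamma)$ is conjugate to $\exp(\varepsilon A(q))$.

\begin{lemma}\label{lem:necessary}
If $\varepsilon$ is small, $q\in\cS(X)$ and $A(q)=A_\lambda$, then $\wid(\lambda)\ge1$.
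\end{lemma}
\begin{proof}
Proposition \ref{prop:kraus} allows us to apply Lemma \ref{lem:floquet}. Since $A_\lambda$ is bounded, \eqref{eq:diag} excludes zeros with $0<|t|\le t_0$, for a uniform $t_0$. Suppose that $|t|\ge t_0$ and $|\im t|\le1$. Lemma \ref{lem:koebe} gives $|F_i(0,t)|\ge c\norm{\exp(tA_\lambda)}_i$. Lemma \ref{lem:floquet} gives $F_i(0,t)-K_i^\lambda(t)=o(\norm{\exp(tA_\lambda)}_i)$. So $K_i^\lambda(t)\ne0$.
\end{proof}

Every exponent is realized by an oper that is concentrated near $\gamma$.

\begin{lemma}\label{lem:section}
Given a ball in $\mathfrak s$ containing $A_F$, there is $C_0$ with the following property. For small $\varepsilon$ there is a holomorphic map $Q$ from this ball to $\op_X(G)$ such that
\[
A(Q(A))=A,\qquad Q(A_F)=0,\qquad |Q(A)|(z)\le C_0e^{-d(z,\tilde\gamma)} .
\]
\end{lemma}
\begin{proof}
Let $q^A$ be the oper on $\DD$ which has the solution $\exp(sA)$ on the strip. For bounded $A$, we have $|q^A|=O(e^{-2R})$ at distance $R$ from the axis. Form the Poincar\'e series
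\[
\Theta(A)=\sum_{g\in\langle\gamma\rangle\backslash\Gamma}g^*q^A .
\]
Its terms correspond to the lifts of $\gamma$. These are uniformly separated, so $O(e^R)$ of them meet any ball of radius $R$. Hence $|\Theta(A)|(z)=O(e^{-d(z,\tilde\gamma)})$.

By the same count, the sum of the terms with $g\ne1$ tends to $0$ on closed substrips as $\varepsilon\to0$. So $A\mapsto A(\Theta(A))$ converges to the identity, uniformly on a larger ball, and it fixes $A_F$. It therefore has a holomorphic inverse on the given ball. Let $Q$ be the composition of this inverse with $\Theta$.
\end{proof}

\subsection{A criterion for transversality}

We now prove a converse to Lemma \ref{lem:necessary}. It is important that it remains valid on the boundary of $\fh^+$.

\begin{prop}\label{prop:sufficient}
Let $\cK$ be a compact set of regular elements of $\overline{\fh^+}$ of width at least $4$, and let $C_0>0$. There are $\varepsilon_0,r_0>0$ with the following property. Suppose that $\varepsilon<\varepsilon_0$, and that $q\in\op_X(G)$ satisfies
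\[
|q|(z)\le C_0e^{-d(z,\tilde\gamma)}+r_0,\qquad A(q)=A_\lambda\text{ with }\lambda\in\cK .
\]
Then $q$ is transverse. If $\lambda\in\fh^+$, then $q$ is Anosov. If $\re\lambda\ne0$, then the holonomy is a quasi-isometric embedding whose image consists of semisimple elements.
\end{prop}
\begin{proof}
We work in each $V=V_i$ in turn. Let $M^A(g,g')$ be the matrix of the model oper $\exp(sA)$, where $A=A_\lambda$ or $A=A_F$. These models are transverse, since their width exceeds $\pi$.

The Fuchsian matrix $M^{A_F}(g,ga_d)$ does not depend on $g$. Up to a scalar, it converges to some $x^0\otimes y^0$ as $d\to\infty$. As in the proof of Proposition \ref{prop:open}, the numbers $y^0(x^0)$, $v^*(x^0)$ and $y^0(v)$ are nonzero.

\smallskip\noindent\emph{Step 1: the model far from the axis.}
Let $g'=ga_d$ with $d>0$. Let $s,s'$ be the strip coordinates of $g0$ and $g'0$, and assume that $|s-s'|\ge t_0$ for a fixed $t_0>0$. We claim the following, uniformly in $A$ and in the other endpoint.
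\begin{itemize}
\item As $g0$ moves far from the axis, $M^A/\norm{M^A}$ approaches the matrices with image in $\CC x^0$.
\item As $g'0$ moves far from the axis, it approaches the matrices that vanish on $\ker y^0$.
\end{itemize}

Let $\psi$ be the strip coordinate composed with $g$. Put $\sigma=\psi'(0)$ and $\tau=\psi''(0)/2\sigma$, and define $\sigma',\tau'$ from $g'$ in the same way. Then $|\sigma|=2/\cosh R$, where $R$ is the distance from $g0$ to the axis, and $|\tau|\le2$ by Bieberbach's inequality. By \eqref{eq:T},
\[
M^A(g,g')=\exp(\tau e)\,\big[D_\sigma\exp((s'-s)A)D_{\sigma'}^{-1}\big]\exp(-\tau'e),
\]
where $D_\sigma$ multiplies vectors of $h$-weight $k$ by $\sigma^{k/2}$.

The width is at least $4$ and $|\im(s'-s)|<\pi$. So Lemma \ref{lem:koebe} bounds every entry of $\exp((s'-s)A)$ by a constant times the corner entry $K_i(s'-s)$. In the bracketed matrix, the rows other than the lowest weight row are therefore $O(|\sigma|)$ times the norm. Thus, up to an error $O(|\sigma|)$, the normalized matrix has image in the line obtained by applying $\exp(\tau e)$ to the lowest weight line.

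This line does not depend on $A$. Take $A=A_F$, and note that $d\to\infty$ as $R\to\infty$. We conclude that the line tends to $\CC x^0$. The second claim is proved in the same way, with columns in place of rows.

\smallskip\noindent\emph{Step 2: choice of constants.}
Let $c>0$ be smaller than $|y^0(x^0)|$, $|v^*(x^0)|$, $|y^0(v)|$, and half the constant of Corollary \ref{cor:koebe} for $d_0=1$. Let $\eta\le c^2/8$ be small, depending only on $G$. We then make the following choices, in order.
\begin{itemize}
\item Choose $L$ so that Fuchsian matrices with $d\ge L$ are, up to a scalar, within $\eta/2$ of $x^0\otimes y^0$.
\item Choose $R_0$ large and $r_0$ small. Along segments of length at most $2L$ that avoid the $R_0$-collars, $M$ is then as close as we wish to the Fuchsian matrix.
\item Choose $t_0>0$ so that $|s-s'|\ge t_0$ whenever the segment from $s$ to $s'$ meets the $R_0$-collar of the axis and has an endpoint outside its $(R_0+1)$-collar.
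\item Choose $R>R_0+1$ so that the errors in Step 1, at distance $R$ from the axis, are much smaller than $\eta$.
\item Choose $\varepsilon_0$ so that the $(R+L)$-collars are at distance at least $L$ from each other. By Lemma \ref{lem:floquet}, we can also make $\norm{M-M^A}/\norm{M^A}$ as small as we wish for pairs of points in one such collar.
\end{itemize}

\smallskip\noindent\emph{Step 3: cutting a segment.}
Consider a geodesic segment. For each $R_0$-collar that it meets, mark its intersection with the corresponding $R$-collar. The unmarked parts avoid the $R_0$-collars, and those between two marked parts have length at least $L$. If an outermost unmarked part is shorter than $L$, add it to the adjacent marked part, when there is one. Cut the unmarked parts of length at least $L$ into pieces with lengths in $[L,2L]$.

This writes the matrix of the segment as $M=M_1\cdots M_m$, with one factor for each piece.

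Suppose first that $m=1$. Then $M$ is close, relative to its norm, to the matrix of a transverse oper. Corollary \ref{cor:koebe} shows that the flags at the endpoints are transverse, unless the segment is very short. In that case \eqref{eq:diag} applies.

Suppose now that $m\ge2$. The cut points bounding marked pieces are at distance $R$ from the corresponding lift. By Steps 1 and 2, each $M_k$ is, up to a scalar, within $\eta$ of some $x_k\otimes y_k$ of norm one. Here $x_k=x^0$ for $k>1$, and $y_k=y^0$ for $k<m$. Corollary \ref{cor:koebe}, applied to the models, gives $|v^*(x_1)|\ge c$ and $|y_m(v)|\ge c$. By Lemma \ref{lem:avalanche}, $v^*(Mv)\ne0$. Hence $q$ is transverse.

\smallskip\noindent\emph{Step 4: growth.}
For $m\ge2$, Lemma \ref{lem:avalanche} also gives $\log\norm M_i=\sum_k\log\norm{M_k}_i+O(m)$ for all $i$. That is, $\mu(M)=\sum_k\mu(M_k)+O(m)$, with a constant depending only on $G$. Each $M_k$ is close to rank one, so $\alpha(\mu(M_k))\ge\log(1/\eta)-O(1)$ for all $\alpha\in\Delta$. Since $\eta$ is small,
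\begin{equation}\label{eq:sum}
\alpha(\mu(M))\ge\tfrac12\sum_k\alpha(\mu(M_k)),\qquad \alpha(\mu(M_k))\ge1 .
\end{equation}

Unmarked pieces have bounded length. For a marked piece of length $d_k$, Lemma \ref{lem:floquet} shows that $\mu(M_k)$ is at bounded distance from $d_k\re\lambda$ or from $-w_0(d_k\re\lambda)$. This holds also when $m=1$.

If $\lambda\in\fh^+$, it follows that every $\alpha(\mu(M))$ grows linearly with the length, so $q$ is Anosov. If $\re\lambda\ne0$, then $\sum_{\alpha\in\Delta}\alpha(\mu(M))$ grows linearly, so the holonomy is a quasi-isometric embedding.

Finally, $\rho(\gamma)$ is semisimple because $\lambda$ is regular. Consider an element of $\Gamma$ that is not conjugate to a power of $\gamma$. Along its axis the pieces have bounded length. By \eqref{eq:sum}, the Jordan projection of its image is regular, so that image is semisimple too.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

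Let $\varepsilon$ be small, and let $q\in\cS(X)$ be Anosov. Then $\rho(\gamma)$ has regular Jordan projection. So $A(q)=A_{\lambda(q)}$ for a unique $\lambda(q)\in\fh^+$, which depends continuously on $q$. By Lemma \ref{lem:necessary}, $\lambda(q)\in\cU$. Hence $m(\lambda(q))$ is constant on each component of the set of transverse Anosov opers.

By Proposition \ref{prop:string}(1), there are $\lambda_1,\dots,\lambda_n\in\cU$ at which $m$ takes distinct values. After scaling, they all have width at least $4$. For small $\varepsilon$, Proposition \ref{prop:sufficient} shows that the opers $Q(A_{\lambda_k})$ of Lemma \ref{lem:section} are transverse and Anosov. They lie in $n$ distinct components.

All components are open, by Theorem \ref{thm:A}, and one of them is $\QH(X)$, by Theorem \ref{thm:B}. So the others are disjoint from its closure. \qed

\subsection{Proof of Theorem \ref{thm:D}}

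Take the point $\lambda^0$ and the path of Proposition \ref{prop:string}(2), and multiply them by a small positive number $R$. Prolong the path by the segment from $\lambda_F$ to $R\lambda_F$, and call its new endpoint $\lambda^0$ again. If $R$ is small, there is a closed ball about $\lambda^0$, consisting of regular elements, such that:
\begin{itemize}
\item the width is at least $4$ on the path, and on the half of the ball where $\re\alpha_1\ge0$;
\item the width is less than $1$ on the other half.
\end{itemize}
Let $\cK$ be the union of the path and the first half of the ball. Take $Q$ and $C_0$ from Lemma \ref{lem:section}, and let $\varepsilon$ be small enough for Lemma \ref{lem:necessary} and Proposition \ref{prop:sufficient}.

Put $q^0=Q(A_{\lambda^0})$. Since $\lambda^0$ is regular, $A(q)=A_{\lambda(q)}$ for a holomorphic function $\lambda(q)$ defined near $q^0$, with $\lambda(q^0)=\lambda^0$. It is a submersion, because $A(Q(A))=A$. Let $u=\alpha_1(\lambda(q))$. Choose a small neighborhood $U$ of $q^0$, within distance $r_0$ of it, in which $\{\re u>0\}$ is connected.

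Where $\re u>0$, the opers of $U$ are Anosov by Proposition \ref{prop:sufficient}. The image of our path under $\lambda\mapsto Q(A_\lambda)$ joins them to the Fuchsian oper through Anosov opers. So they lie in $\QH(X)$.

Where $\re u=0$, the Jordan projection of $\rho(\gamma)$ is singular, so the opers are not Anosov. Where $\re u<0$, they are not transverse, by Lemma \ref{lem:necessary}. So they are not in $\QH(X)$, by Theorem \ref{thm:B}.

This identifies $U\cap\QH(X)$ and $U\cap\partial\QH(X)$. The statement about holonomies is the last assertion of Proposition \ref{prop:sufficient}. \qed

\appendix
\section{Proof of Lemma \ref{lem:product}}

Let $N^-$ be the unipotent group opposite to $B$. For regular $\lambda$ there is a unique $\nu=\nu(\lambda)\in N^-$ with $\Ad(\nu)\lambda=f+\lambda$, and it is rational in $\lambda$. The expansion holds with
\[
c_\chi=v^*(\nu\pi_\chi\nu^{-1}v),
\]
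where $\pi_\chi$ is the projection onto the weight space of $\chi$. Since $A_{w\lambda}=A_\lambda$, comparing exponents for generic $\lambda$ gives $c_{w\chi}(w\lambda)=c_\chi(\lambda)$. The scaling rule for $K_i$ shows that $c_\chi$ is homogeneous of degree $-n_i=-\sum_{\alpha>0}\omega_i(\alpha^\vee)$.

Let $\chi\in W\omega_i$, with weight vector $v_\chi$ and dual coordinate $v_\chi^*$. Then
\[
c_\chi=v^*(\nu v_\chi)\,v_\chi^*(\nu^{-1}v).
\]
By Lemma \ref{lem:generic}, the function
\[
v^*\big(\exp(-t(f+\lambda))\nu v_\chi\big)=e^{-t\chi(\lambda)}v^*(\nu v_\chi)
\]
is not identically zero. So the first factor of $c_\chi$ is nonzero. The second is nonzero for the same reason.

Thus $c_{\omega_i}$ has no zeros or poles off the root hyperplanes, and it is a constant multiple of $\prod_{\alpha>0}\alpha^{-k_\alpha}$ for some integers $k_\alpha$. Given its degree, it is enough to prove that $k_\alpha\le\omega_i(\alpha^\vee)$ for every $\alpha>0$. By the $W$-symmetry, this reduces to the following statement. If $\chi\in W\omega_i$ and $p=\chi(\alpha_k^\vee)\ge0$, then $c_\chi$ has a pole of order at most $p$ along $\alpha_k=0$.

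Near a generic point of that hyperplane, $\ad(f_k+\lambda)$ is invertible on the span of the negative root spaces other than $\mathfrak g_{-\alpha_k}$. So $f+\lambda=\Ad(\nu')(f_k+\lambda)$, with $\nu'\in N^-$ holomorphic in $\lambda$. Hence
\[
\nu=\nu'\exp\big(f_k/\alpha_k(\lambda)\big).
\]
Now $f_k^{p+1}v_\chi=0$, and $v_\chi^*\circ f_k=0$ because $\chi+\alpha_k$ is not a weight. So the first factor of $c_\chi$ has a pole of order at most $p$, and the second is holomorphic. \qed

\end{document}
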